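\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{question}[theo]{Question}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}

\title{Degrees of rational maps from general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $A$ be a very general principally polarized abelian variety of dimension $g$. We show that a dominant rational map $A\dashrightarrow\PP^g$ given by theta functions of order $n$, with arbitrary base locus, has degree at least $\exp(cg/\log(gn))$, where $c>0$ is an absolute constant. For $n\geq2$ bounded by a power of $g$, the smallest such degree is thus $\exp(g^{1+o(1)})$, while the earlier lower bounds were linear in $g$. The same estimate holds for pencils on curves cut out by theta functions. We also obtain results on the self-correspondences of $A$ and on the degrees of finite morphisms from $A$.
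\end{abstract}

\section{Introduction}

The degree of irrationality ${\rm irr}(X)$ of a complex projective variety $X$ is the smallest degree of a dominant rational map $X\dashrightarrow\PP^{\dim X}$. It is at least the covering gonality of $X$, and the problem of estimating these invariants for abelian varieties goes back to \cite{alzatipirola} and \cite{bdelu}. Throughout this paper, $(A,\theta)$ is a very general principally polarized abelian variety of dimension $g\geq2$. Extending a method of Pirola \cite{pirola}, Voisin \cite{voisin} proved that the covering gonality of $A$ grows at least like $\log g$. The linear bound she conjectured was proved by Martin \cite{martin}, and Colombo, Martin, Naranjo and Pirola \cite{cmnp} obtained ${\rm irr}(A)\geq(3g+1)/2$ for $g\geq3$. On the other side, a general projection of the Kummer variety gives a map of degree $2^gg!$.

Our main result shows that the upper bound is much closer to the truth for all maps given by theta functions whose order is not itself nearly exponential in $g$. We say that rational functions $f_1,\ldots,f_g$ on $A$ are {\it of order $n$} if $f_i=s_i/s_0$, where $s_0,\ldots,s_g$ are sections of a line bundle of class $n\theta$. Nothing is assumed about the common zeros of the $s_i$.

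\begin{theo}\label{theomain}
Let $f_1,\ldots,f_g$ be algebraically independent rational functions of order $n$ on $A$. Let $C$ be an irreducible component of a general fiber of $(f_1,\ldots,f_{g-1})$, and let $k$ be the degree of $f_g$ on $C$. Then
$$k\geq\exp\Big(\frac{g}{1000\,\log(gn)}\Big).$$
\end{theo}

Denote by ${\rm irr}_n(A)$ the smallest degree of a dominant map $(f_1,\ldots,f_g):A\dashrightarrow\PP^g$ of order $n$. This is the polarized degree of irrationality of $(A,n\theta)$, in the sense of Moretti \cite{moretti}. As the degree of such a map is a multiple of $k$, we get:

\begin{coro}\label{coroirr}
For any $n\geq2$, one has
$$\exp\Big(\frac{g}{1000\,\log(gn)}\Big)\leq{\rm irr}_n(A)\leq2^gg!.$$
In particular, ${\rm irr}_n(A)=\exp(g^{1+o(1)})$ if $\log n\leq g^{o(1)}$, and ${\rm irr}_n(A)$ grows faster than any power of $g$ if $\log n=o(g/\log g)$.
\end{coro}

The difficulty lies entirely in the base locus, since without base points the degree is $n^gg!$. For comparison, Moretti and Rojas \cite{morettirojas} use linear systems with base points to construct, on any Jacobian, maps of order $g+1$ and degree $2^g$.

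One has ${\rm irr}(A)=\min_n{\rm irr}_n(A)$, and we expect that the dependence on $n$ can be removed.

\begin{conj}\label{conj}
There is a constant $c>1$ such that ${\rm irr}(A)\geq c^g$.
\end{conj}

We do not prove this conjecture, and we obtain no new bound for ${\rm irr}(A)$ or for the covering gonality without a condition on the order. Section \ref{secdiscussion} explains where this condition is used.

The results of \cite{voisin}, \cite{martin}, \cite{cmnp} rest on rational equivalence of zero-cycles. We study instead the self-correspondences of $A$ defined by the fibers of the map (see \cite{lazmartin} for other uses of self-correspondences in this subject). An essential input is the following theorem \cite[Theorem 1.1]{es}, which builds on \cite{egfs}. Let
$$P:=\prod_{p\ {\rm prime},\ p\leq g/2}p.$$

\begin{theo}\label{theoes}(Engel--Schreieder)
The class of any curve $\Gamma\subset A$ is an integral multiple of $P\,\theta^{g-1}/(g-1)!$. In particular, $\theta\cdot\Gamma$ is divisible by $gP$.
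\end{theo}

By a {\it correspondence} we mean an irreducible subvariety $Z\subset A\times A$ of dimension $g$ which dominates both factors. We call $Z$ {\it finite} if both projections are finite morphisms, and {\it linear} if it is the graph of a map $z\mapsto\pm z+a$. With $\theta_i:=pr_i^*\theta$, we set
$$\delta_1(Z):=\frac{\theta_1^{g-1}\theta_2\cdot Z}{g!},\qquad \delta_2(Z):=\frac{\theta_1\theta_2^{g-1}\cdot Z}{g!}.$$

\begin{theo}\label{theocorr}
(i) A correspondence $Z$ with $\delta_1(Z)<P$ and $\delta_2(Z)<P$ is finite.

(ii) Let $\pi:A\rightarrow X$ be a finite morphism of degree $d$ onto a normal projective variety. Then either $\pi$ is the quotient by a finite group of maps $z\mapsto\pm z+a$, or $d$ is divisible by $\binom{g}{m}$ for all $m<g/2$.
\end{theo}

This is proved in Section \ref{seccorr}. It reduces Theorem \ref{theomain} to finding, when $k$ is small, a nonlinear correspondence with small $\delta_1$ and $\delta_2$ in the fibers of the map. B\'ezout's theorem gives only exponential bounds for these numbers, which are too large to be compared with $P$. The main step of the paper is a volume inequality for families of pencils, Proposition \ref{propvolume}, obtained by expanding sections at the ramification points of $f_g$. In Section \ref{secproof} we deduce from it a subexponential bound (Proposition \ref{propsmall}), and then Theorem \ref{theomain}.

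Apart from Theorem \ref{theoes}, the generality of $A$ is used only through the fact that its Hodge group is ${\rm Sp}_{2g}$. In particular ${\rm NS}(A)=\mathbb{Z}\theta$ and ${\rm End}(A)=\mathbb{Z}$. Line bundles are written additively.

\section{Proof of Theorem \ref{theocorr}}\label{seccorr}

We will use twice the following result \cite[Proposition 3.5]{einlaz}.

\begin{theo}\label{theoel}(Ein--Lazarsfeld)
Let $\Delta\subset A$ be an effective divisor of class $n\theta$. Let $\mu:Y\rightarrow A$ be birational with $Y$ smooth projective, and let $E\subset Y$ be a prime divisor with coefficient $a_E$ in $K_{Y/A}$. Then
$${\rm ord}_E\,\mu^*\Delta\leq n(a_E+1).$$
In particular, $\Delta$ has multiplicity at most $gn$ at every point.
\end{theo}

\subsection{Correspondences which are not finite}

Let $W$ be a finite union of correspondences, of degree $d$ over the first factor. Its general fibers define a rational map $\phi_W:A\dashrightarrow A^{(d)}$.

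\begin{lemm}\label{lesym}
The projection $pr_1:W\rightarrow A$ is finite if and only if $\phi_W$ is a morphism.
\end{lemm}

\begin{proof}
Let $\Gamma\subset A\times A^{(d)}$ be the closure of the graph of $\phi_W$. The fiber $W_a$ is the union of the supports of the cycles belonging to $\Gamma_a$. Hence $W\rightarrow A$ is finite if and only if the birational morphism $\Gamma\rightarrow A$ is finite. As $A$ is normal, this means that it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theocorr}, (i)]
By symmetry, it suffices to show that $\delta:=\delta_1(Z)\geq P$ when $\phi_Z$ is not defined at some point $a\in A$.

Let $N$ be the ample line bundle on $A^{(d)}$ whose pull-back to $A^d$ is the box product of $d$ copies of a theta bundle. A morphism from a smooth projective curve $\Gamma$ to $A^{(d)}$ defines a $1$-cycle with integral coefficients on $\Gamma\times A$, and $N\cdot\Gamma$ is the $\theta$-degree of its image in $A$. By Theorem \ref{theoes}, the degree of $N$ on any curve is thus divisible by $gP$.

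Choose $m$ such that $mN$ is very ample. The map $\phi_Z$ is then given by a linear system without fixed components, and by intersecting with a general complete intersection curve we see that its class is $m\delta\theta$. The point $a$ is a base point, so the general member has multiplicity $\nu>0$ at $a$. By Theorem \ref{theoel}, $\nu\leq gm\delta$.

Let $q:Y\rightarrow{\rm Bl}_aA$ be a birational morphism, with $Y$ smooth projective, such that $\phi_Z$ induces a morphism $\phi:Y\rightarrow A^{(d)}$. Let $\ell$ be a line in the exceptional divisor of ${\rm Bl}_aA$. As $q_*\phi^*(mN)$ is the class of the strict transform of the general member, we have
$$m\,\phi^*N\cdot q^*\ell=\nu.$$
Since $q^*\ell$ is the class of a $1$-cycle with integral coefficients, $\nu/m$ is a positive multiple of $gP$. Hence $gP\leq g\delta$.
\end{proof}

\subsection{Finite morphisms}

The next argument uses traces of holomorphic forms, as in \cite{alzatipirola}, together with the integrality of the trace on cohomology.

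\begin{proof}[Proof of Theorem \ref{theocorr}, (ii)]
Let $W$ be the disjoint union of desingularizations of the correspondences contained in $A\times_XA$, with projections $p_1,p_2:W\rightarrow A$. The operator $\Pi:=p_{1*}p_2^*$ is an endomorphism of the integral Hodge structures $H^j(A,\mathbb{Z})$, and $\Pi(1)=d$.

An ample class on $X$ pulls back to a positive multiple of $\theta$. Hence $p_1^*\theta=p_2^*\theta$ in $H^2(W,\mathbb{Q})$, and $\Pi$ commutes with multiplication by $\theta$. It therefore preserves the primitive cohomology $H^j_{prim}$. This is an absolutely irreducible representation of ${\rm Sp}_{2g}$, so $\Pi$ acts on it by a scalar $c_j$.

Assume that $c_j\neq0$ for some $j$ with $0<j<g$. A holomorphic $j$-form $\alpha$ is primitive, so $c_j\alpha=\pi^*{\rm Tr}_\pi\alpha$ on a dense open set. It follows that $p_1^*\alpha=p_2^*\alpha$. At a general point of $W$, the automorphism $dp_2\circ dp_1^{-1}$ of $T_{A,0}$ thus acts trivially on $\bigwedge^jT_{A,0}$. As $0<j<g$, it is multiplication by a root of unity $\zeta$, which is constant on each component of $W$. The image of this component is then a translate of an abelian subvariety of $A\times A$ whose tangent space is the graph of $\zeta$. Hence $\zeta\in{\rm End}(A)\otimes\mathbb{Q}=\mathbb{Q}$. All the correspondences in $A\times_XA$ are thus linear. They form a group of order $d$, and $\pi$ is the quotient by this group.

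Assume now that $c_j=0$ for $0<j<g$, and let $m<g/2$. Write $\theta=\eta_1+\ldots+\eta_g$, where $\eta_i=\alpha_i\wedge\beta_i$ for a symplectic basis of $H^1(A,\mathbb{Z})$. Consider the Lefschetz decomposition
$$\eta_1\cdots\eta_m=t\,\frac{\theta^m}{m!}+\sum_{i=1}^m\theta^{m-i}\gamma_i,\qquad\gamma_i\in H^{2i}_{prim}.$$
Multiplying by $\theta^{g-m}/(g-m)!$ gives $1=t\binom{g}{m}$. On the other hand, the class $\Pi(\eta_1\cdots\eta_m)=dt\,\theta^m/m!$ is integral. As $\theta^m/m!$ is indivisible, $\binom{g}{m}$ divides $d$.
\end{proof}

Let now $\phi:A\dashrightarrow X$ be a dominant rational map of finite degree $k$, and let $x_1,\ldots,x_k\in A(\overline{\CC(X)})$ be the points of its geometric generic fiber. The smallest subvariety $Z_{ij}\subset A\times A$ defined over $\CC$ and containing $(x_i,x_j)$ is a correspondence. We call the $Z_{ij}$ the {\it correspondences of $\phi$}.

\begin{coro}\label{corofinite}
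If one of the correspondences of $\phi$ is finite and not linear, then $k\geq\binom{g}{m}$ for all $m<g/2$.
\end{coro}

\begin{proof}
Write $i\sim j$ if $Z_{ij}$ is finite. This is an equivalence relation, because $Z_{il}$ is contained in the composition of $Z_{ij}$ and $Z_{jl}$. It is invariant under the Galois group of $\CC(X)$, which permutes the $x_i$ transitively. Let $I$ be the class of $1$ and $d:=|I|\leq k$.

The set $I$ is stable under the stabilizer of $x_1$, so $W:=\bigcup_{i\in I}Z_{1i}$ has degree $d$ over the first factor. By Lemma \ref{lesym}, $\pi:=\phi_W:A\rightarrow A^{(d)}$ is a morphism. Every $a\in A$ belongs to the support of $\pi(a)$, so $\pi$ is finite, of degree at most $d$ onto its image. For $i\in I$, a Galois automorphism sending $x_1$ to $x_i$ preserves $I$, whence $\pi(x_i)=\pi(x_1)$. By assumption, one of the $Z_{1i}$ with $i\in I$ is not linear. We conclude by applying Theorem \ref{theocorr}, (ii) to the morphism from $A$ to the normalization of $\pi(A)$.
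\end{proof}

\section{A volume inequality for families of pencils}\label{secvolume}

In this section, $S$ is a smooth projective variety of dimension $g-1$, and
$$p:\cC\rightarrow S,\qquad(x,f):\cC\rightarrow A\times\PP^1$$
is a family of stable maps without marked points. We assume that the generic fiber $\cC_\eta$ is smooth of genus $h$, that $f$ has degree $k\geq2$ on it, and that each ramification point of $f$ on the geometric generic fiber is given by a section $\sigma:S\rightarrow\cC$. The variety $\cC$ is normal and projective. Set
$$\omega:=\omega_{\cC/S},\qquad F:=f^*\mathcal{O}(1),\qquad M:=\omega+2F,\qquad b:=2h-2+2k.$$
The differential $df$ is a nonzero section of $M$ which vanishes along the sections $\sigma$. If $e_\sigma$ is the ramification index at $\sigma$, then $\sum_\sigma(e_\sigma-1)=b$.

A section $\sigma$ may pass through nodes of the fibers. However, the universal curve over the stack of stable maps is the stack of one-pointed stable maps \cite{bm}. Hence there is a family of nodal curves $\cC'\rightarrow S$, with a contraction $\cC'\rightarrow\cC$, such that $\sigma$ lifts to a section in the smooth locus of $\cC'\rightarrow S$. The contraction only collapses rational curves to nodes, so it preserves the relative dualizing sheaf. The conormal bundle of the lifted section is therefore $\sigma^*\omega$.

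\subsection{Two lemmas}

The first lemma is a variant of Arakelov's positivity theorem.

\begin{lemm}\label{lenef}
The line bundle $M$ is nef.
\end{lemm}

\begin{proof}
Let $\Gamma$ be a smooth projective curve mapping to $\cC$. Pulling back the family to $\Gamma$ and applying the construction above, we get a family of one-pointed stable maps whose section $\Gamma'$ satisfies $\Gamma'^2=-\omega\cdot\Gamma$. After a finite base change, the components of the generic fiber and the branches at its nodes are defined over $\CC(\Gamma)$. Let $\Sigma\rightarrow\Gamma$ be the normalization of the component containing $\Gamma'$, and let $k_0$ be the degree of $F$ on its fibers.

If $k_0>0$, then $k_0\Gamma'-F$ has degree $0$ on the fibers, so its square is nonpositive by the Hodge index theorem. As $F^2=0$, we get $\Gamma'^2\leq2F\cdot\Gamma/k_0$, and thus $M\cdot\Gamma\geq0$.

If $k_0=0$, the generic fiber of $\Sigma$, marked by $\Gamma'$ and by the preimages of the nodes, is a stable pointed curve, because $A$ contains no rational curve. On the stabilization of $\Sigma$, the section has nonpositive self-intersection, since the cotangent line classes are nef on the moduli spaces of stable pointed curves \cite[Chapter XIV]{acg}. A fortiori $\Gamma'^2\leq0$, and again $M\cdot\Gamma\geq0$.
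\end{proof}

Let $\sigma$ be a ramification section, of index $e$. The automorphisms of the formal neighborhood of $\sigma$ in $\cC_\eta$ which preserve $f$ form a cyclic group of order $e$. We choose a generator $\iota_\sigma$. Its graph is a branch of a unique component of $\cC_\eta\times_{\PP^1}\cC_\eta$, which is not the diagonal. Let
$$Z_\sigma\subset\cC\times_{S\times\PP^1}\cC$$
be the closure of this component, with its reduced structure. It contains the section $(\sigma,\sigma)$. The branch is a $\CC(S)$-rational point $z_\sigma$ of the normalization of the generic fiber of $Z_\sigma$.

The next lemma bounds the poles of Taylor coefficients at $z_\sigma$. It uses the rescaling familiar from Eisenstein's theorem on algebraic power series.

\begin{lemm}\label{letaylor}
Let $L$ be a line bundle on $Z_\sigma$, and let $V_j\subset H^0(Z_\sigma,L)$ be the space of sections vanishing to order at least $j$ at $z_\sigma$. There is a linear injection
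$$V_j/V_{j+1}\hookrightarrow H^0\big(S,\ (\sigma,\sigma)^*L+j\,\sigma^*((e+1)\omega+2F)\big).$$
\end{lemm}

\begin{proof}
Let ${\rm Spec}\,R$ be a small affine neighborhood of an arbitrary point of $S$. The completion of $\cC'$ along the section is ${\rm Spf}\,R[[t]]$ over this neighborhood. In a suitable affine coordinate on $\PP^1$, we have
$$f-f\circ\sigma=at^e+a_1t^{e+1}+a_2t^{e+2}+\ldots,\qquad a,a_i\in R,\quad a\neq0.$$
The leading coefficients $a$ glue to a section of $\sigma^*(e\omega+2F)$ on $S$. Substituting $t=av$, we get
$$f-f\circ\sigma=a^{e+1}v^e(1+a_1v+a_2av^2+\ldots)=a^{e+1}w^e,$$
where $w=v(1+a_1v+\ldots)^{1/e}$ satisfies $R[[w]]=R[[v]]$. The automorphism $\iota_\sigma$ multiplies $w$ by a root of unity, so $\iota_\sigma(v)\in vR[[v]]$. The pair $(av,a\,\iota_\sigma(v))$ therefore defines a formal arc over $R$ in $Z_\sigma$, centered along $(\sigma,\sigma)$.

Trivialize $L$ near this section, and expand $s\in V_j$ at $z_\sigma$ as
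$$s=c_jt^j+c_{j+1}t^{j+1}+\ldots,\qquad c_i\in\CC(S).$$
The restriction of $s$ to the arc lies in $R[[v]]$, so $a^jc_j\in R$. Now $c_j$ is a well-defined rational section of $(\sigma,\sigma)^*L+j\sigma^*\omega$, which is zero exactly when $s\in V_{j+1}$. The required injection is $s\mapsto a^jc_j$.
\end{proof}

\subsection{The volume inequality}

For a line bundle $D$ on $\cC$, we denote by $\deg D$ its degree on the fibers of $p$, and by $D_1,D_2$ its two pull-backs to $\cC\times_{S\times\PP^1}\cC$. If $D$ comes from $S\times\PP^1$, they coincide and we omit the index.

\begin{prop}\label{propvolume}
Let $\mathcal{R}$ be a set of at least $b/(2k^2)$ ramification sections $\sigma$ which have the same $Z_\sigma=Z$. Let $Q$ be a nef line bundle on $\cC$ coming from $S\times\PP^1$, and let $D$ be a line bundle on $\cC$ such that $D-M$ is nef. Assume that $\deg Q\leq b$ and $\deg D\leq3b$. Then
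\begin{equation}\label{eqvolume}
(Q+D_1+D_2)^g\cdot Z\leq g\,(Q+k^9D)^g\cdot\cC.
\end{equation}
\end{prop}

\begin{proof}
We count sections by their leading terms, as one does for Okounkov bodies \cite{lazmus}. By Lemma \ref{lenef}, the line bundles $L:=Q+D_1+D_2$ on $Z$ and $N:=Q+k^9D$ on $\cC$ are nef. Both projections $Z\rightarrow\cC$ have degree at most $k$, so $L$ has degree at most $7kb$ on the generic fiber of $Z$. Let $\tau:=14k^3$, so that $\tau|\mathcal{R}|\geq7kb$. A section of $mL$ which vanishes to order $>\tau m$ at all the points $z_\sigma$, $\sigma\in\mathcal{R}$, is then zero. Filtering successively by the order of vanishing at these points and applying Lemma \ref{letaylor}, we get
$$h^0(Z,mL)\leq\sum_{\sigma\in\mathcal{R}}\sum_{j=0}^{\tau m}h^0(S,\sigma^*B_{\sigma,j}),$$
where $B_{\sigma,j}:=m(Q+2D)+j((e_\sigma+1)\omega+2F)$.

As $e_\sigma\leq k$ and $\tau(k+1)\leq k^9-2$, the difference
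$$mN-B_{\sigma,j}=m(k^9-2)D-j(e_\sigma+1)M+2je_\sigma F$$
is nef for $j\leq\tau m$. Let $J:=K_S+gJ_0$, with $J_0$ very ample on $S$. By Kodaira vanishing and Castelnuovo--Mumford regularity, the sum of $J$ and any nef line bundle is globally generated. Hence
$$h^0(Z,mL)\leq(\tau m+1)\sum_{\sigma\in\mathcal{R}}h^0(S,m\sigma^*N+J).$$
Letting $m$ tend to infinity, the asymptotic Riemann--Roch theorem for nef line bundles \cite[Corollary 1.4.41]{laz} gives
$$L^g\leq g\tau\sum_{\sigma\in\mathcal{R}}N^{g-1}\cdot\sigma(S).$$
The $\sigma(S)$ are distinct components of the divisor of $df$, and $N-k^9M$ is nef. The last sum is thus at most $N^{g-1}\cdot M\leq k^{-9}N^g$. Since $\tau\leq k^9$, this proves (\ref{eqvolume}).
\end{proof}

\section{Proof of Theorem \ref{theomain}}\label{secproof}

We keep the notation of Theorem \ref{theomain}. As $A$ contains no rational curve, $k\geq2$. This already proves the theorem for $g\leq2000$, and we assume from now on that $g>2000$.

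Let $\mu:Y\rightarrow A$ be a birational morphism, with $Y$ smooth projective, such that $(s_0:\ldots:s_{g-1})$ and $f_g$ induce morphisms from $Y$ to $\PP^{g-1}$ and $\PP^1$. Let $Y\rightarrow S_0\rightarrow\PP^{g-1}$ be the Stein factorization of the first one. We now write $C$ for the general fiber of $Y\rightarrow S_0$ and $h$ for its genus. The rational map
$$\phi:A\dashrightarrow S_0\times\PP^1$$
has degree $k$. Set $\lambda:=(g+5)n$. We are going to prove the following statement.

\begin{prop}\label{propsmall}
There is a nonlinear correspondence $\overline{Z}$ of $\phi$ such that, for any integer $T\geq1$ with $k^{9T+1}\leq P$, one has
$$\delta_1(\overline{Z}),\ \delta_2(\overline{Z})\leq(g\lambda)^{1+g/T}k^{9T+1}.$$
\end{prop}

\subsection{Numerical estimates}

By properness of the stack of stable maps \cite{bm}, there is a generically finite morphism $S\rightarrow S_0$, with $S$ smooth projective, such that the pull-back of the generic fiber of $Y\rightarrow S_0$ extends to a family of stable maps $(x,f):\cC\rightarrow A\times\PP^1$ over $S$. Enlarging $S$ if necessary, we may assume that the ramification points of $f$ are given by sections. We are then in the situation of Section \ref{secvolume}.

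We write $\theta$ also for its pull-backs to $Y$ and $\cC$, and $G$ for the pull-backs of $\mathcal{O}_{\PP^{g-1}}(1)$. On $\cC$ we consider the nef classes
$$H:=G+F,\qquad D:=M+\theta.$$
If $\epsilon$ is the degree of $S\rightarrow S_0$, then $x:\cC\rightarrow A$ also has degree $\epsilon$, and on $\cC$ we have
\begin{equation}\label{eqtop}
\theta^g=\epsilon\,g!,\qquad H^g=g\,G^{g-1}F\geq\epsilon.
\end{equation}

\begin{lemm}\label{legenus}
One has $\theta\cdot C\leq2(2h-2)$. Consequently $\deg D\leq3b$ and $b\geq P$.
\end{lemm}

\begin{proof}
This is an inequality of Noether--Fano type. Write $K_Y=\sum a_EE$, the sum being over the exceptional divisors of $\mu$, so that $a_E\geq1$. The pull-back $G_0\subset Y$ of a general hyperplane of $\PP^{g-1}$ contains none of them, and $\mu_*G_0$ has class $n'\theta$ for some $n'\geq1$. By Theorem \ref{theoel},
$$\mu^*\mu_*G_0=G_0+\sum m_EE,\qquad m_E\leq n'(a_E+1)\leq2n'a_E.$$
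We intersect with $C$, using $G_0\cdot C=0$, $E\cdot C\geq0$ and $K_Y\cdot C=2h-2$. This gives the first inequality. The other two follow, since $\deg D=b+\theta\cdot C$, and $\theta\cdot C\geq gP$ by Theorem \ref{theoes}.
\end{proof}

\begin{lemm}\label{ledegree}
On $\cC$, one has $(H+D)\cdot\theta^{g-1}\leq\lambda\,\theta^g$.
\end{lemm}

\begin{proof}
The classes $n\theta-G$ and $n\theta-F$ are effective, since the $f_i$ are of order $n$. As $H+D=G+3F+\omega+\theta$, it suffices to prove that $\omega\cdot\theta^{g-1}\leq g\,G\cdot\theta^{g-1}$. We have
$$\omega=R_x-p^*R_S+gG,$$
where $R_x$ and $R_S$ are the Jacobian divisors of $x:\cC\rightarrow A$ and $S\rightarrow\PP^{g-1}$. Divisors contracted by $x$ have zero intersection with $\theta^{g-1}$. Let $E\subset\cC$ be a prime divisor which is not contracted, and let $r$ be the ramification index of $x$ along $E$. It remains to show that $E$ has coefficient at least $r-1$ in $p^*R_S$.

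If $E$ dominates $S$, then $r=1$, because $\cC_\eta$ is obtained from the generic fiber of $Y\rightarrow S_0$ by extension of the ground field. Otherwise, $E$ maps onto a divisor $E'\subset S$, and $p$ is smooth at the generic point of $E$. At a general point of the image of $E'$ in $\PP^{g-1}$, choose algebraic local coordinates $y_1,\ldots,y_{g-1}$ such that $y_1$ vanishes on this image. As $y_1$ belongs to $\CC(A)$, the positive integer ${\rm ord}_{E'}\,y_1={\rm ord}_E\,y_1$ is a multiple of $r$. Hence $dy_1\wedge\ldots\wedge dy_{g-1}$ vanishes to order at least $r-1$ along $E'$.
\end{proof}

\subsection{Choice of the correspondence}

For a ramification section $\sigma$, let $\overline{Z}_\sigma\subset A\times A$ be the image of $Z_\sigma$ under $x\times x$. It is a correspondence of $\phi$.

\begin{lemm}\label{lechoice}
There is a set $\mathcal{R}$ of at least $b/(2k^2)$ ramification sections which have the same $Z_\sigma=Z$, and for which $\overline{Z}:=\overline{Z}_\sigma$ is not linear.
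\end{lemm}

\begin{proof}
Assume that $\overline{Z}_\sigma$ is linear, so that $x\circ\iota_\sigma=\pm x+a$ with $a\in A(\CC)$. Recall that $\iota_\sigma$ fixes $\sigma$, and that $x$ maps $\cC_\eta$ birationally onto its image in $A_{\CC(S)}$. The sign $+$ would give $a=0$ and $\iota_\sigma={\rm Id}$, which is excluded. So the sign is $-$. Then $\iota_\sigma^2={\rm Id}$, that is, $e_\sigma=2$, and furthermore $2\,x\circ\sigma=a$.

The prime divisor of $Y$ swept out by $\sigma$ is thus contracted by $\mu$ to a point, and its coefficient in $K_Y$ is at least $g-1$. As $K_Y\cdot C=2h-2$, there are at most $(2h-2)/(g-1)\leq b/2$ such sections. The remaining ones satisfy $\sum(e_\sigma-1)\geq b/2$, so their number is at least $b/(2k)$. Finally, there are fewer than $k$ possibilities for $Z_\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsmall}]
Let $Z$ and $\overline{Z}$ be as in Lemma \ref{lechoice}. For a given $Q$, the factor $k^9$ in (\ref{eqvolume}) may multiply the volume by as much as $k^{9g}$. We first find a multiple $Q=uH$ for which the loss is much smaller.

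For $u>0$, let $\Phi(u):=(H+u^{-1}D)^g$, computed on $\cC$. By (\ref{eqtop}), $\Phi(u)\geq\epsilon$. The Khovanskii--Teissier inequality \cite[Theorem 1.6.1]{laz} and Lemma \ref{ledegree} give
$$\Phi(1)\leq\frac{((H+D)\cdot\theta^{g-1})^g}{(\theta^g)^{g-1}}\leq\lambda^g\epsilon\,g!\leq(g\lambda)^g\epsilon.$$
The product of the $T$ ratios $\Phi(k^{9(i-1)})/\Phi(k^{9i})$, $1\leq i\leq T$, is thus at most $(g\lambda)^g$. One of them is at most $\kappa:=(g\lambda)^{g/T}$. For the corresponding integer $u=k^{9i}\leq k^{9T}$, this reads
\begin{equation}\label{eqscale}
(uH+k^9D)^g\leq\kappa\,(uH+D)^g.
\end{equation}

By Lemma \ref{legenus}, $\deg(uH)=uk\leq P\leq b$ and $\deg D\leq3b$, so Proposition \ref{propvolume} applies with $Q=uH$. Let $N_1:=uH+D_1$, which is nef and big on $Z$. From (\ref{eqvolume}) and (\ref{eqscale}), we get on $Z$
$$g\,N_1^{g-1}D_2\leq(N_1+D_2)^g\leq g\kappa\,N_1^g.$$
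Siu's criterion \cite[Theorem 2.2.15]{laz} says that a difference $B-B'$ of nef classes on a $g$-dimensional projective variety is big if $B^g>gB^{g-1}B'$. Hence $g\kappa N_1-D_2$ is pseudoeffective. We intersect it with $\theta_1^{g-1}$. Using Lemma \ref{ledegree} and the fact that $D_2-\theta_2$ is nef, we obtain on $Z$
$$\theta_1^{g-1}\theta_2\leq\theta_1^{g-1}D_2\leq g\kappa\,\theta_1^{g-1}N_1\leq g\kappa u\lambda\,\theta_1^g.$$
By the projection formula, the same inequality between the outer terms holds on $\overline{Z}$, where $\theta_1^g\leq k\,g!$. Thus
$$\delta_1(\overline{Z})\leq g\lambda\kappa uk\leq(g\lambda)^{1+g/T}k^{9T+1}.$$
Exchanging the two projections gives the same bound for $\delta_2(\overline{Z})$.
\end{proof}

\subsection{End of the proof}

If the correspondence $\overline{Z}$ of Proposition \ref{propsmall} is finite, Corollary \ref{corofinite} gives $k\geq\binom{g}{m}\geq2^m$ with $m=\lfloor(g-1)/2\rfloor$, which is stronger than Theorem \ref{theomain}. Otherwise, Theorem \ref{theocorr}, (i) and Proposition \ref{propsmall} show that
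\begin{equation}\label{eqfinal}
P\leq(g\lambda)^{1+g/T}k^{9T+1}
\end{equation}
whenever $k^{9T+1}\leq P$. As (\ref{eqfinal}) is trivial when $k^{9T+1}>P$, it holds for every $T\geq1$.

By \cite[(3.16)]{rs}, one has $\sum_{p\leq y}\log p>y(1-1/\log y)$ for $y\geq41$. Since $g>2000$, this gives $\log P\geq0.42\,g$. Let $\Lambda:=\log(g\lambda)$, so that $1\leq\Lambda\leq3\log(gn)$. If $\Lambda\geq g/50$, the bound in Theorem \ref{theomain} is less than $2$ and there is nothing to prove. If $\Lambda<g/50$, we take $T:=\lceil4\Lambda\rceil$ in (\ref{eqfinal}) and get
$$(9T+1)\log k\geq0.42\,g-0.02\,g-0.25\,g=0.15\,g.$$
As $9T+1\leq46\Lambda\leq138\log(gn)$, we conclude that $\log k\geq g/(1000\log(gn))$. Theorem \ref{theomain} is proved.\hfill$\Box$

\section{Further discussion}\label{secdiscussion}

We made no attempt to optimize the constant $1000$. The factor $\log g$, which remains when $n$ is fixed, reflects the gap between the two volumes in (\ref{eqtop}) and the factor $g$ in Lemma \ref{ledegree}. Removing it would give a truly exponential bound for ${\rm irr}_n(A)$.

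The order $n$ enters the proof only through Lemma \ref{ledegree}. The other lemmas and Proposition \ref{propvolume} hold for an arbitrary dominant map. For a given subfield $K\subset\CC(A)$, we are also free to choose the generators of smallest order, and a Cremona transformation may lower the order considerably. This leads to the following question.

\begin{question}\label{question}
Is ${\rm irr}(A)$ attained by a map of order $n$ with $\log n=o(g/\log g)$?
\end{question}

By Corollary \ref{coroirr}, a positive answer would imply that ${\rm irr}(A)$ grows faster than any power of $g$.

The covering gonality studied in \cite{voisin} seems harder. Our curves are the fibers of a rational fibration of $A$, so a pencil on them defines self-correspondences of $A$ of degree at most $k$ over each factor. For an arbitrary covering family, this degree also involves the number of curves through a general point, which is not controlled by the gonality.

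\end{document}
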